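\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]

\def\eps{\epsilon}
\def\R{{\mathbb R}}
\def\QQ{{\mathcal Q}}
\def\LL{{\mathcal L}}
\def\TT{{\mathcal T}}
\def\KK{{\mathcal K}}
\def\YY{{\mathcal Y}}
\def\DD{{\mathcal D}}
\def\BB{{\mathcal B}}
\def\EE{{\mathcal E}}
\def\RR{{\mathcal R}}
\def\SS{{\mathcal S}}
\def\One{{\mathbf 1}}
\def\pO{{\partial\Omega}}
\def\grad{\nabla_{\!x}}
\def\gradv{\nabla_{\!v}}
\def\dx{\,{\mathrm d}x}
\def\dv{\,{\mathrm d}v}
\def\ds{\,{\mathrm d}\sigma_x}
\def\<{\langle}
\def\>{\rangle}
\def\Ah{\widehat A}
\def\Bh{\widehat B}

\begin{document}

\title[Steady Navier-Stokes Limit with Large Data]
      {The Steady Navier-Stokes Limit for \\
       the Boltzmann Equation with Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}


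\begin{abstract}
Steady solutions of the hard sphere Boltzmann equation in a bounded
domain were constructed in \cite{EGKM}, and shown to converge to the
steady Navier-Stokes-Fourier system, for small forces and small wall
data.  We go beyond that result in three directions.  First, we allow
an arbitrary force, wall temperature, and tangential wall velocity.
The wall data may even grow like $\eps^{-1/12}$ as the Knudsen number
$\eps$ vanishes.  Second, for fixed data we prove the fluid limit for
all steady solutions in a neighborhood of equilibrium that does not
shrink with $\eps$.  Third, when the fluid solutions are nondegenerate,
we show that they are in one-to-one correspondence with these kinetic
solutions.
\end{abstract}

\maketitle


\section{Introduction}

In this paper we derive the steady incompressible Navier-Stokes-Fourier
system from the steady Boltzmann equation over a smooth bounded
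connected domain $\Omega\subset\R^3$, with no restriction on the size
of the data.  The unknowns of this system are a velocity $u(x)$, a
pressure $p(x)$, and a temperature fluctuation $\theta(x)$.  They satisfy
\begin{equation}
  \label{NSF}
  u\cdot\grad u + \grad p = \nu\Delta_x u + \Phi \,, \qquad
  \grad\cdot u = 0 \,, \qquad
  u\cdot\grad\theta = \kappa\Delta_x\theta \,,
\end{equation}
together with the boundary conditions
\begin{equation}
  \label{NSF-BC}
  u = u_w \,, \qquad \theta = \theta_w \quad \hbox{on $\pO$} \,.
\end{equation}
The wall velocity satisfies $u_w\cdot n=0$, where $n$ is the outward
unit normal.  The coefficients $\nu$ and $\kappa$ are fixed, so the
Reynolds number is measured by the size of $u_w$ and of the force
$\Phi$.  Leray \cite{Le} proved that a solution always exists.  For
large data there can be several \cite[Chapter IX]{Ga}.

On the kinetic side we write the density as $F=MG$, where
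$M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$, and we set
$\<f\>=\int_{\R^3}fM\dv$.  The steady Boltzmann equation at Knudsen
number $\eps$ is
\begin{equation}
  \label{BE}
  \TT G = \frac1\eps\,\QQ(G,G) \,, \qquad
  \TT G = v\cdot\grad G + \eps^2\,\Phi\cdot(\gradv G - vG) \,.
\end{equation}
Here $\QQ$ is the symmetric bilinear operator determined by
\begin{equation}
  \nonumber
  \QQ(G,G) = \int_{\R^3}\!\int_{{\mathbb S}^2}
             \big(G_1'G' - G_1G\big)\,|(v_1-v)\cdot\omega|
             \,{\mathrm d}\omega\,M_1\dv_1 \,,
\end{equation}
where $G_1$, $G'$, $G_1'$ are the values of $G$ at $v_1$, at
$v'=v+((v_1-v)\cdot\omega)\omega$, and at $v_1'=v+v_1-v'$.

The wall has velocity $\eps u_w$ and temperature $T_w=1+\eps\theta_w$,
and it reflects particles diffusely.  Let $\gamma_\pm G$ be the traces
of $G$ on $\Sigma_\pm=\{(v,x)\in\R^3\times\pO:\pm v\cdot n>0\}$, and let
$\<f\>_\pO=\sqrt{2\pi}\,\<\One_{\Sigma_+}f\,v\cdot n\>$.  We require
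\begin{equation}
  \label{BE-BC}
  \gamma_-G = W\,\<\gamma_+G\>_\pO \,, \qquad
  W = \frac1{T_w^2}
      \exp\!\Big(\frac{|v|^2}2-\frac{|v-\eps u_w|^2}{2T_w}\Big) \,,
\end{equation}
and we fix the total mass by
\begin{equation}
  \label{mass}
  \int_\Omega\<G\>\dx = |\Omega| \,.
\end{equation}
The function $W$ is even in $v\cdot n$ and $\<W\>_\pO=1$.  Hence
\eqref{BE-BC} makes the mass flux $\<\gamma G\,v\cdot n\>$ vanish on
$\pO$.

If $G=1+\eps g_\eps$, then formally \cite{BGL} the fluctuations
$g_\eps$ tend to the infinitesimal Maxwellian
\begin{equation}
  \label{iota}
  \iota(u,\theta)
  = \Big(\frac1{|\Omega|}\int_\Omega\theta\dx - \theta\Big)
    + u\cdot v + \tfrac12\big(|v|^2-3\big)\theta \,,
\end{equation}
where $(u,\theta)$ solves (\ref{NSF}, \ref{NSF-BC}).  For the
initial-value problem the corresponding limit has been justified for
large data in the setting of renormalized solutions
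\cite{GS04, GS09, LM}, also in bounded domains with isothermal walls at
rest \cite{JM}.  Those proofs start from a bound on the initial
entropy.  The steady problem offers no such bound, and its fluid limit
was singled out as an open problem in \cite{Go}.

Steady solutions near equilibrium were constructed at fixed Knudsen
number in \cite{Gui, EGKM13}.  Their fluid limit was studied in special
geometries, such as a slab \cite{ELM} and the Taylor-Couette and
B\'enard configurations near the first bifurcation \cite{AN, AEMN}.
The closest result to ours is that of Esposito, Guo, Kim, and Marra
\cite{EGKM}.  They treated general bounded domains with $u_w=0$, under
the assumption that $\Phi$ and $\theta_w$ are small.  Later work covers
slow flow past an obstacle \cite{EGM}, Maxwell boundary conditions
\cite{Me}, and wall temperatures whose variation is small but
independent of $\eps$ \cite{EGMW}.  To our knowledge, every result in a
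general domain requires a small Reynolds number.  A kinetic counterpart
of Leray's theorem has been missing.

Here we supply it.  First, we construct nonnegative solutions of
(\ref{BE}--\ref{mass}) for arbitrary data and all small $\eps$.
Second, we show that any solution in a fixed neighborhood of $G=1$ has
fluctuations of order $\eps$, so that the limit holds for all of them.
Third, we determine which fluid solutions are attained, and we count
the kinetic solutions when the fluid solutions are nondegenerate.

The entropy bound of Section 6 draws on the treatment of the acoustic limit by Jiang,
Levermore, and Masmoudi \cite{JLM}.  They handle fluctuations much
larger than $\eps$ by working with approximate conservation laws.  The
interior defects are controlled by the entropy dissipation, and the
boundary terms by the Darroz\`es-Guiraud information \cite{DG}, as in
\cite{MS}.  The mass flux is the only flux through the wall that has to
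be identified.  We prove a related inequality: the fluid moments
of a steady solution differ from a field in $H^1_0$ by defects of these
two kinds.  Applied to the linearized equation, it reduces the kinetic
problem to a small perturbation of Leray's fixed point problem.  Applied
to the nonlinear equation, it lets us close the entropy balance with
the background flow of Hopf \cite{Ho}, in the thin layer form of
\cite{DC}.  Test functions built from elliptic problems come from
\cite{EGKM13}, and ones close to ours appear in \cite{EGMW}.  We use the
linear theory of \cite{EGKM} as it stands.

Section 2 fixes the framework.  Section 3 states our theorems and
deduces them from two propositions.  Section 4 controls the
conservation defects.  Section 5 carries out the reduction, and
Section 6 proves the entropy bound.


\section{Framework}

Throughout, $\Phi\in C^1(\overline\Omega;\R^3)$, the wall data are of
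class $C^2$, and
$$
  \Lambda = 1 + \|u_w\|_{C^2(\pO)} + \|\theta_w\|_{C^2(\pO)} \,.
$$
Unless we say otherwise, constants depend only on $\Omega$ and $\Phi$.

\subsection{The Collision Operator}

Let $\LL f=-2\QQ(1,f)$, and let $a(v)$ be the collision frequency of
$M$, which is comparable to $1+|v|$.  The operator $\LL$ is
self-adjoint in $L^2(M\dv)$, and its null space is spanned by $1$, $v$,
and $|v|^2$.  We write $P$ for the orthogonal projection onto this
space and $f^\perp=f-Pf$.  Set
$$
  A = v\otimes v - \tfrac13|v|^2I \,, \qquad
  B = \tfrac12(|v|^2-5)\,v \,.
$$
Let $\Ah$ and $\Bh$ be the solutions of $\LL\Ah=A$ and $\LL\Bh=B$ that
are orthogonal to the null space.  They grow at most polynomially
\cite{GS05}.  Their gradients lie in $L^2(M\dv)$, as is seen by
differentiating these equations with $\LL-a$ written as Hilbert's
integral operator \cite{CIP}.  The positive constants $\nu$ and
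$\kappa$ are given by
\begin{equation}
  \label{coeffs}
  \<\Ah_{ij}A_{kl}\>
  = \nu\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}
            -\tfrac23\delta_{ij}\delta_{kl}\big) \,, \qquad
  \<\Bh_iB_j\> = \tfrac52\kappa\,\delta_{ij} \,.
\end{equation}
If $f=\rho+u\cdot v+\frac12(|v|^2-3)\theta$, then $2\QQ(f,f)=\LL(f^2)$,
and therefore \cite{BGL}
\begin{equation}
  \label{fluxes}
  \<\Ah\,\QQ(f,f)\> = u\otimes u - \tfrac13|u|^2I \,, \qquad
  \<\Bh\,\QQ(f,f)\> = \tfrac52\,\theta u \,.
\end{equation}

Fix $k\geq4$ such that $|\Ah|+|\Bh|\leq C(1+|v|)^{k-1}$.  Let
$\varpi=e^{(\frac14-\beta)|v|^2}$, where $\beta\in(0,\frac18]$ is fixed
in Theorem \ref{Linear-Thm} below.  We use the norms
\begin{gather*}
  |f|_a = \<af^2\>^{1/2} \,, \qquad
  |f|_* = \big\<(1+|v|)^k|f|\big\> \,, \\
  \|f\|_p = \big\|\,|f|_a\big\|_{L^p(\Omega)} \quad (p=2,4) \,, \qquad
  \|f\|_\infty = \operatorname*{ess\,sup}\,|f|/\varpi \,.
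\end{gather*}
Note that $|f|_*\leq C|f|_a\leq C\|f\|_\infty$ and $|Pf|_a\leq C|f|_*$.
For functions on the boundary we also set
$$
  |r|_\partial = \big\<(1+|v|)^k|r|\,|v\cdot n|\big\> \,, \qquad
  \|r\|_{2,\partial}^2 = \int_\pO\<r^2|v\cdot n|\>\ds \,,
$$
with functions on $\Sigma_\pm$ extended by zero.  We will use the
classical estimates \cite{CIP}
\begin{gather}
  \label{Q-L2}
  \<f\LL f\> \geq c\,|f^\perp|_a^2 \,, \qquad
  |a^{-1}\QQ(f,g)|_a \leq C|f|_a|g|_a \,, \\
  \label{Q-Linf}
  \|a^{-1}\QQ(f,g)\|_\infty \leq C\|f\|_\infty\|g\|_\infty \,, \qquad
  |\<\Ah\,\QQ(f,g)\>| + |\<\Bh\,\QQ(f,g)\>| \leq C|f|_*|g|_* \,.
\end{gather}

\subsection{Solutions and the Linear Theory}

Suppose that $\|f\|_\infty$ and $\|a^{-1}\TT f\|_\infty$ are finite.
Then $f$ has a trace $\gamma f$ with
$\|\gamma f\|_\infty\leq\|f\|_\infty$, and
\begin{equation}
  \label{Green}
  \int_\pO\<\gamma f\,\psi\,v\cdot n\>\ds
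  - \int_\Omega\big\<f\,(v\cdot\grad\psi+\eps^2\Phi\cdot\gradv\psi)\big\>\dx
  = \int_\Omega\<\psi\,\TT f\>\dx \,.
\end{equation}
Moreover, $Mf$ obeys the chain rule for the vector field
$v\cdot\grad+\eps^2\Phi\cdot\gradv$, up to the boundary \cite{Mi}.
By density, $\psi$ may be any sum of products $\phi(x)\zeta(v)$ with
$\phi\in W^{1,1}(\Omega)$, $\zeta$ of polynomial growth, and
$\gradv\zeta\in L^2(M\dv)$.  By a {\em solution} we mean a function $G$
with $\|G\|_\infty<\infty$ that satisfies \eqref{BE} in the sense of
distributions, as well as \eqref{BE-BC} and \eqref{mass}.

Let $X$ be the Banach space of pairs $\xi=(S,r)$, with $S$ defined on
$\R^3\times\Omega$ and $r$ on $\Sigma_-$, such that $\<S\>=0$ in
$\Omega$, $\<r\,v\cdot n\>=0$ on $\pO$, and
\begin{align*}
  \|\xi\|_X
  & = \|a^{-1}S^\perp\|_2 + \eps^{-1}\|PS\|_2
      + \eps^{3/2}\|a^{-1}S\|_\infty \\
  & \quad + \eps^{-1/2}\|r\|_{2,\partial} + \eps^{1/2}\|r\|_\infty
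    < \infty \,.
\end{align*}

\begin{Thm}
\label{Linear-Thm}
{\em (Esposito, Guo, Kim, and Marra \cite{EGKM})}
Fix $\beta>0$ small enough.  There exist $\eps_1>0$ and $C<\infty$ such
that for every $\eps\leq\eps_1$ and every $\xi=(S,r)\in X$ the problem
\begin{equation}
  \label{Linear}
  \TT h + \frac1\eps\LL h = S \,, \qquad
  \gamma_-h = \<\gamma_+h\>_\pO + r \,, \qquad
  \int_\Omega\<h\>\dx = 0
\end{equation}
has a unique solution with $\|h\|_\infty<\infty$.  It satisfies
\begin{equation}
  \label{Linear-Est}
  \|h\|_2 + \frac{\|h^\perp\|_2}\eps
  + \frac{\|\One_{\Sigma_+}(\gamma h-\<\gamma_+h\>_\pO)\|_{2,\partial}}
         {\eps^{1/2}}
  + \eps^{1/2}\|h\|_\infty
  \leq C\|\xi\|_X \,.
\end{equation}
\end{Thm}

\noindent
{\bf Remark.}  In \cite{EGKM} this is the steady
$L^2$--$L^6$--$L^\infty$ estimate, written for $\sqrt M\,h$.  The
smallness of the data is used there for the nonlinear problem, not for
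this estimate.

\subsection{The Fluid Problem}

Let $H$ be the space of pairs $y=(w,\vartheta)$ in
$H^1_0(\Omega;\R^3\times\R)$ with $\grad\cdot w=0$.  For
$z=(\phi,\varphi)\in H$ we set
$$
  (y,z)_H = \int_\Omega\big(\nu\,\grad w:\grad\phi
            + \kappa\,\grad\vartheta\cdot\grad\varphi\big)\dx \,.
$$

We extend the wall data into a layer of small thickness $\ell$.  Let $d$
be the distance to $\pO$, and let $\eta$ be a smooth cutoff equal to $1$
near $0$ and to $0$ on $[1,\infty)$.  Take $C^2$ extensions $\tilde u$
of $n\times u_w$ and $\tilde\theta$ of $\theta_w$ with norms at most
$C\Lambda$.  Define
$$
  U = \operatorname{curl}\big(\eta(d/\ell)\,d\,\tilde u\big) \,, \qquad
  \Theta = \eta(d/\ell)\,\tilde\theta \,.
$$
Then $\grad\cdot U=0$, and $(U,\Theta)=(u_w,\theta_w)$ on $\pO$.  Both
fields vanish where $d\geq\ell$.  They are bounded by $C\Lambda$, and
their gradients by $C\Lambda/\ell$.  The Poincar\'e inequality in the
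layer gives
\begin{equation}
  \label{Hopf}
  \int_\Omega\big(|\grad U|+|\grad\Theta|\big)\,|y|^2\dx
  \leq C\Lambda\ell\,\|y\|_H^2 \qquad \hbox{for every $y\in H$} \,,
\end{equation}
where $C$ does not depend on $\ell$.

Given $y=(w,\vartheta)$, put $u=U+w$ and $\theta=\Theta+\vartheta$, and
define $\KK(y)\in H$ by
\begin{equation}
  \label{K-Def}
\begin{aligned}
  (\KK(y),z)_H = \int_\Omega\Big(
    & (u\otimes u-\nu\grad U):\grad\phi + \Phi\cdot\phi \\
    & + (\theta u-\kappa\grad\Theta)\cdot\grad\varphi\Big)\dx \,.
\end{aligned}
\end{equation}
The map $\KK$ is quadratic and compact.  Its fixed points correspond to
the $H^1$ solutions of (\ref{NSF}, \ref{NSF-BC}).  Such a solution is
{\em nondegenerate} if $I-\KK'(y)$ is invertible.  The {\em index} of an
isolated solution is the Leray-Schauder index of $I-\KK$ at $y$.

Take $z=y$ in \eqref{K-Def}.  The integrals of $(u\cdot\grad w)\cdot w$
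and $\vartheta\,u\cdot\grad\vartheta$ vanish.  The remaining quadratic
terms are the integrals of $-(w\cdot\grad U)\cdot w$ and
$-\vartheta\,w\cdot\grad\Theta$, to which \eqref{Hopf} applies.  The
linear terms are at most
$C(1+\Lambda^2\ell^{1/2}+\Lambda\ell^{-1/2})\|y\|_H$.  We fix
$\ell=c_1/\Lambda$ with $c_1$ small, and obtain
\begin{equation}
  \label{Leray}
  (\KK(y),y)_H \leq \tfrac14\|y\|_H^2 + C_1\Lambda^{3/2}\|y\|_H
\end{equation}
for some $C_1\geq1$.  With this choice of $\ell$ we set
$g_w=\iota(U,\Theta)$.


\section{Main Result}

\subsection{Main Theorems}

\begin{Thm}
\label{Existence-Thm}
{\em (Existence Theorem)}
There exist $c_0>0$ and $C_0<\infty$, depending only on $\Omega$ and
$\Phi$, such that whenever
$$
  \eps\,\Lambda^{12} \leq c_0
$$
the problem {\em(\ref{BE}--\ref{mass})} has a nonnegative solution with
$\|G-1\|_\infty\leq C_0\,\eps^{1/2}\Lambda^3$.
\end{Thm}

\begin{Thm}
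\label{Limit-Thm}
{\em (Steady Limit Theorem)}
Fix $\Phi$, $u_w$, and $\theta_w$.  There exists $\sigma_0>0$ such that,
for all small $\eps$, the set $\SS_\eps$ of solutions with
$\|G-1\|_\infty\leq\sigma_0$ is nonempty and consists of nonnegative
functions.  Moreover:
\begin{itemize}
\item[(a)] If $\eps_j\to0$ and $1+\eps_jg_j\in\SS_{\eps_j}$, then along
a subsequence $\|g_j-\iota(u,\theta)\|_4\to0$, where $(u,\theta)$ solves
{\em(\ref{NSF}, \ref{NSF-BC})}.
\item[(b)] For every isolated solution $(u,\theta)$ of nonzero index
there is a family $1+\eps g_\eps\in\SS_\eps$ with
$\|g_\eps-\iota(u,\theta)\|_4\to0$ as $\eps\to0$.
\item[(c)] Suppose that all solutions of {\em(\ref{NSF}, \ref{NSF-BC})}
are nondegenerate, and list them as $(u^i,\theta^i)$, $1\leq i\leq N$.
Then for all small $\eps$ the set $\SS_\eps$ has exactly $N$ elements
$1+\eps g^i_\eps$, and
$$
  \|g^i_\eps-\iota(u^i,\theta^i)\|_4 \leq C\eps^{1/4} \,.
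$$
\end{itemize}
Here $\sigma_0$, $C$, and the threshold for $\eps$ depend on the data.
\end{Thm}

The first theorem covers every fixed Reynolds number, and also wall
speeds as large as $\eps^{11/12}$ times a small constant.  The second
concerns solutions whose fluctuations could a priori be of order one
rather than of order $\eps$.  The hypothesis of (c) holds for generic
forces, by the theorem of Foias and Temam \cite{FT}.  Indeed, it
concerns only the velocity, because the linearized system is triangular
and its temperature block is coercive.  We make no claim about
stability, about solutions far from equilibrium, or about the
optimality of the exponents.

\subsection{Proof of the Main Theorems}

The proof rests on two steps.  The first is Proposition
\ref{Reduction-Prop}.  It provides $c_2>0$ such that, if
\begin{equation}
  \label{R-range}
  R \geq \Lambda^{3/2} \qquad\hbox{and}\qquad \eps^{1/4}R \leq c_2 \,,
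\end{equation}
then there is a continuous compact map $\KK_\eps:B_R\to H$ on the closed
ball of radius $R$ with the following properties.
\begin{itemize}
\item[(R1)] The map $\KK_\eps-\KK$ is bounded by $C\eps^{1/4}R^3$ and
has Lipschitz constant at most $C\eps^{1/4}R^2$.
\item[(R2)] Each fixed point $y$ of $\KK_\eps$ determines a solution
$G^y=1+\eps g^y$.  Distinct fixed points give distinct solutions, and
$$
  \|g^y\|_\infty \leq C\eps^{-1/2}R^2 \,, \qquad
  \|g^y-g_w-\iota y\|_4 \leq C\eps^{1/4}R^2 \,.
$$
\item[(R3)] Every solution $G=1+\eps g$ with $\|G-1\|_\infty\leq c_2$
and $\|Pg\|_4^2+\Lambda^2\leq c_2R$ is of the form $G^y$.
\end{itemize}
The second step is Section 6.  Lemma \ref{Positivity-Lem} shows that
solutions close to $1$ are nonnegative.  Proposition \ref{Entropy-Prop}
shows that, for fixed data, they satisfy $\|Pg\|_4\leq C_*$.

To prove Theorem \ref{Existence-Thm} take $R=4C_1\Lambda^{3/2}$.  If
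$c_0$ is small then so is $\eps^{1/4}R^2$.  By \eqref{Leray} and (R1),
$$
  (\KK_\eps(y),y)_H \leq \tfrac12R^2 + C\eps^{1/4}R^4 < R^2
  \qquad\hbox{when $\|y\|_H=R$} \,.
$$
Hence $y=t\KK_\eps(y)$ has no solution on this sphere for $t\in[0,1]$,
and the Leray-Schauder theorem gives a fixed point in $B_R$.  By (R2) we
obtain a solution with $\|G-1\|_\infty\leq C\eps^{1/2}\Lambda^3$.  It is
nonnegative by Lemma \ref{Positivity-Lem}.

We turn to Theorem \ref{Limit-Thm}.  Choose $\sigma_0\leq c_2$ so small
that both results of Section 6 apply.  Then fix
$R\geq4C_1\Lambda^{3/2}$ with $C_*^2+\Lambda^2\leq c_2R$.  By (R2) and
(R3), for small $\eps$ the map $y\mapsto G^y$ is a bijection from the
fixed points of $\KK_\eps$ onto $\SS_\eps$.  By \eqref{Leray}, all fixed
points of $\KK$ lie in the interior of $B_R$.

Fixed points $y_j$ of $\KK_{\eps_j}$ satisfy
$y_j=\KK(y_j)+O(\eps_j^{1/4})$.  As $\KK$ is compact, a subsequence
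converges in $H$ to a fixed point $y$ of $\KK$.  Since
$g_w+\iota y=\iota(u,\theta)$, assertion (a) follows from (R2).

For (b), take a closed ball around the given fixed point $y_0$ that
contains no other.  On its boundary $\|y-\KK(y)\|_H$ is bounded away
from zero.  By (R1) and homotopy invariance, $I-\KK_\eps$ has nonzero
degree on this ball for small $\eps$.  So $\KK_\eps$ has a fixed point
there, and by the argument for (a) it tends to $y_0$.

For (c), the fixed points $y^i$ of $\KK$ are isolated and form a compact
set, so there are finitely many.  By (R1) the map
$$
  y \mapsto y - \big(I-\KK'(y^i)\big)^{-1}\big(y-\KK_\eps(y)\big)
$$
is a contraction of a small ball around $y^i$, whose radius does not
depend on $\eps$.  Thus $\KK_\eps$ has exactly one fixed point in that
ball, at distance $O(\eps^{1/4})$ from $y^i$.  By the argument for (a)
it has no fixed point outside these balls when $\eps$ is small.  The
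estimate in (c) follows from (R2).  \qed


\section{Control of the Conservation Defects}

With each $z=(\phi,\varphi)\in H$ we associate
$$
  \check z = \phi\cdot v + \tfrac15(|v|^2-5)\,\varphi \,, \qquad
  \hat z = \Ah:\grad\phi + \tfrac25\,\Bh\cdot\grad\varphi \,.
$$
The first is a collision invariant that vanishes on $\pO$.  The second
is orthogonal to all collision invariants.  Because $\grad\cdot\phi=0$,
they are related by
\begin{equation}
  \label{corrector}
  v\cdot\grad\check z = \LL\hat z \,.
\end{equation}

\begin{Prop}
\label{Defect-Prop}
Let $\TT f=q$, with $\|f\|_\infty$ and $\|a^{-1}q\|_\infty$ finite.
Assume that
$$
  \<q\> = 0 \ \hbox{ in $\Omega$} \,, \qquad
  \<\gamma f\,v\cdot n\> = 0 \ \hbox{ on $\pO$} \,, \qquad
  \int_\Omega\<f\>\dx = 0 \,.
$$
Let $b=\gamma f-\<\gamma_+f\>_\pO$, and define $y\in H$ by
$(y,z)_H=\int_\Omega\<q\,\hat z\>\dx$.  Then for $p=2$ and $p=4$,
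\begin{equation}
  \label{Defect-Est}
\begin{aligned}
  \|Pf-\iota y\|_p \leq C\Big(
   & \big\|\,|f^\perp|_*\big\|_{L^p(\Omega)}
     + \big\|\,|b|_\partial\big\|_{L^{2p/3}(\pO)} \\
   & + \|\<vq\>\|_{L^2(\Omega)} + \eps^2\|f\|_2\Big) \,.
\end{aligned}
\end{equation}
\end{Prop}

\begin{proof}
Write $Pf=\rho+u\cdot v+\frac12(|v|^2-3)\theta$ and $y=(w,\vartheta)$.
Let $p'$ be the dual exponent of $p$.  Because the boundary mass flux
vanishes, \eqref{Green} with $\psi=\pi(x)$ gives
\begin{equation}
  \label{mass-law}
  \int_\Omega u\cdot\grad\pi\dx = 0 \qquad
  \hbox{for every $\pi\in W^{1,p'}(\Omega)$} \,.
\end{equation}

Given $(\zeta,\zeta_0)$ of norm one in $L^{p'}(\Omega;\R^3\times\R)$,
solve
$$
  -\nu\Delta_x\phi+\grad\pi = \zeta \,, \qquad
  \grad\cdot\phi = 0 \,, \qquad
  -\kappa\Delta_x\varphi = \zeta_0 \,,
$$
with $z=(\phi,\varphi)=0$ on $\pO$.  The $L^{p'}$ theory of these
problems \cite{Ga} bounds $z$ in $W^{2,p'}$ and $\grad\pi$ in $L^{p'}$.
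By the Sobolev and trace theorems, $\grad z$ is then bounded in
$L^2(\Omega)$ and in the dual of $L^{2p/3}(\pO)$.  In particular
$z\in H$, and
$$
  \int_\Omega\<q\,\hat z\>\dx = (y,z)_H
  = \int_\Omega(w\cdot\zeta+\vartheta\,\zeta_0)\dx \,.
$$
On the other hand, \eqref{coeffs}, parity, and \eqref{mass-law} give
\begin{align*}
  -\int_\Omega\<Pf\;v\cdot\grad\hat z\>\dx
  & = -\int_\Omega\big(\nu\,u\cdot\Delta_x\phi
                      +\kappa\,\theta\,\Delta_x\varphi\big)\dx \\
  & = \int_\Omega(u\cdot\zeta+\theta\,\zeta_0)\dx \,.
\end{align*}
Now take $\psi=\hat z$ in \eqref{Green}.  Since
$\<\hat z\,v\cdot n\>=0$, we may replace $\gamma f$ by $b$ in the
boundary term.  We find
\begin{align*}
  \int_\Omega\big((u-w)\cdot\zeta+(\theta-\vartheta)\zeta_0\big)\dx
  & = \int_\Omega\big\<f^\perp v\cdot\grad\hat z
                  + \eps^2f\,\Phi\cdot\gradv\hat z\big\>\dx \\
  & \quad - \int_\pO\<b\,\hat z\,v\cdot n\>\ds \,.
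\end{align*}
By H\"older's inequality and duality, the $L^p$ norms of $u-w$ and
$\theta-\vartheta$ are bounded by the right-hand side of
\eqref{Defect-Est}.

It remains to estimate $\rho$.  For $\phi\in W_0^{1,p'}(\Omega;\R^3)$
the choice $\psi=\phi\cdot v$ in \eqref{Green} gives
$$
  -\int_\Omega(\rho+\theta)\,\grad\cdot\phi\dx
  = \int_\Omega\Big(\<Af^\perp\>:\grad\phi
    + \big(\<vq\>+\eps^2\rho\,\Phi\big)\cdot\phi\Big)\dx \,.
$$
The divergence has a bounded right inverse from the mean zero functions
of $L^{p'}$ to $W_0^{1,p'}$ \cite{Ga}, and $W^{1,p'}\subset L^2$.  Hence
$\rho+\theta$ minus its mean obeys the same bound.  Because $\rho$ has
mean zero, \eqref{Defect-Est} follows from the definition \eqref{iota}.
\end{proof}

We apply this to the linear problem.  Define $\YY S\in H$ by
$$
  (\YY S,z)_H = \int_\Omega\big\<S\,(\hat z+\eps^{-1}\check z)\big\>\dx \,,
$$
so that
\begin{equation}
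  \label{Y-Bnd}
  \|\YY S\|_H \leq C\big(\|a^{-1}S^\perp\|_2+\eps^{-1}\|PS\|_2\big) \,.
\end{equation}
For $y\in H$ let $Jy$ be obtained by extending $y$ by zero, mollifying
at scale $\eps$, and restricting to $\Omega$.  Since $H\subset L^6$,
\begin{equation}
  \label{J-Bnd}
  \|Jy\|_{L^\infty} \leq C\eps^{-1/2}\|y\|_H \,, \qquad
  \|Jy-y\|_{L^4} \leq C\eps^{1/4}\|y\|_H \,.
\end{equation}
For fixed $\eps$ the operator $J$ is compact from $H$ to $L^\infty$.
Finally, set
$$
  [f] = \|f\|_4 + \eps^{3/4}\|f\|_\infty \,.
$$

\begin{Lem}
\label{Linear-Lem}
Let $h$ solve \eqref{Linear} with data $\xi=(S,r)\in X$, and define
$\DD\xi=h-\iota J\YY S$.  Then
$$
  [\DD\xi] \leq C\eps^{1/4}\|\xi\|_X \,, \qquad
  \big\|\<\gamma_+h\>_\pO\big\|_{L^2(\pO)} \leq C\|\xi\|_X \,.
$$
\end{Lem}

\begin{proof}
We may assume $\|\xi\|_X=1$.  Proposition \ref{Defect-Prop} applies to
$f=h$ with $q=S-\eps^{-1}\LL h$.  By \eqref{corrector} and by
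\eqref{Green} with $\psi=\check z$, the resulting $y$ satisfies
\begin{align*}
  (y,z)_H
  & = \int_\Omega\<S\hat z\>\dx
      - \frac1\eps\int_\Omega\<h\,v\cdot\grad\check z\>\dx \\
  & = (\YY S,z)_H + \eps\int_\Omega\Phi\cdot\<h\,\gradv\check z\>\dx \,.
\end{align*}
Thus $\|y-\YY S\|_H\leq C\eps$.

We next bound the defects.  By \eqref{Linear-Est}, $h^\perp$ is
$O(\eps)$ in $L^2$ and $O(\eps^{-1/2})$ in $L^\infty$.  Similarly $b$,
which equals $r$ on $\Sigma_-$, is $O(\eps^{1/2})$ in $L^2$ and
$O(\eps^{-1/2})$ in $L^\infty$.  Interpolation gives
$$
  \|h^\perp\|_4 + \big\|\,|b|_\partial\big\|_{L^{8/3}(\pO)}
  \leq C\eps^{1/4} \,.
$$
Also $\<vq\>=\<vS\>$ is $O(\eps)$ in $L^2$.  Therefore
\eqref{Defect-Est} with $p=4$ and \eqref{J-Bnd} yield
$\|\DD\xi\|_4\leq C\eps^{1/4}$.  By \eqref{Linear-Est} and \eqref{J-Bnd}
we also have $\|\DD\xi\|_\infty\leq C\eps^{-1/2}$.  This proves the
first estimate.

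For the second, note that $\|a^{-1}q\|_2\leq C$.  Let $\tilde n$ be a
smooth extension of $n$, and let $\zeta(v)\geq0$ be a nonzero smooth
radial function with compact support.  Testing the equation for
$(Mh)^2$ against $(\tilde n\cdot v)\zeta$ gives
$$
  \int_\pO\!\int_{\R^3}(M\gamma h)^2(v\cdot n)^2\zeta\dv\ds
  \leq C\|h\|_2\big(\|h\|_2+\|a^{-1}q\|_2\big) \leq C \,.
$$
The estimate follows because $\<\gamma_+h\>_\pO=\gamma h-b$ does not
depend on $v$ and $\|b\|_{2,\partial}\leq C$.
\end{proof}


\section{Reduction to the Fluid Variables}

\begin{Prop}
\label{Reduction-Prop}
There exists $c_2>0$ such that, whenever \eqref{R-range} holds, there is
a continuous compact map $\KK_\eps:B_R\to H$ that satisfies {\em(R1)},
{\em(R2)}, and {\em(R3)}.
\end{Prop}

\begin{proof}
We begin by writing the Boltzmann problem as an equation in $X$.  The
function $G=1+\eps g$ is a solution if and only if $g$ has total mass
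zero and
$$
  \TT g+\frac1\eps\LL g = \QQ(g,g)+\eps\,\Phi\cdot v \,, \qquad
  \gamma_-g = \frac{W-1}\eps + W\<\gamma_+g\>_\pO \,.
$$
Let $W_1=u_w\cdot v+\frac12(|v|^2-4)\theta_w$.  As $\eps\Lambda$ is
small,
\begin{equation}
  \label{W-Bnd}
  |W-1| \leq C\eps\Lambda\,e^{|v|^2/16} \,, \qquad
  |W-1-\eps W_1| \leq C\eps^2\Lambda^2e^{|v|^2/16} \,.
\end{equation}
Since $\<|v|^2\>_\pO=4$ and $\grad\cdot U=0$, we have
$$
  g_w-\<g_w\>_\pO = W_1 \ \hbox{ on $\pO$} \,, \qquad
  v\cdot\grad g_w = A:\grad U+B\cdot\grad\Theta \,.
$$
It follows that $G$ is a solution if and only if $h=g-g_w$ solves
\eqref{Linear} with data
\begin{equation}
  \label{xi-Eqn}
  \xi = \xi_0 + \big(\QQ(g,g),0\big) + \BB\xi \,.
\end{equation}
Here $\BB\xi=\big(0,(W-1)\<\gamma_+h\>_\pO\big)$ is linear in $\xi$, and
$$
  \xi_0 = \Big(\eps\,\Phi\cdot v-\TT g_w \,,\
          \frac{W-1-\eps W_1}\eps+(W-1)\<g_w\>_\pO\Big) \,.
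$$
All three terms in \eqref{xi-Eqn} satisfy the two constraints that
define $X$.  We have $P(v\cdot\grad g_w)=0$ and $P\QQ=0$.  Hence
\eqref{W-Bnd}, Lemma \ref{Linear-Lem}, and (\ref{Q-L2}, \ref{Q-Linf})
give
\begin{equation}
  \label{three-Bnds}
\begin{gathered}
  \|\xi_0\|_X \leq C\Lambda^2 \,, \qquad
  \|\BB\xi\|_X \leq C\eps^{1/2}\Lambda\|\xi\|_X \,, \\
  \big\|\big(\QQ(f,g),0\big)\big\|_X \leq C[f][g] \,.
\end{gathered}
\end{equation}

We have $h=\iota J\YY S+\DD\xi$.  We now treat $\YY S$ as an independent
variable $y$.  For $y\in B_R$ and $\xi\in X$ put
$$
  g(y,\xi) = g_w+\iota Jy+\DD\xi \,,
$$
and let $\Psi_y(\xi)$ be the right-hand side of \eqref{xi-Eqn} with
$g=g(y,\xi)$.  Solutions then correspond to the pairs $(y,\xi)$ with
$\xi=\Psi_y(\xi)$ and $y=\YY S$.

By \eqref{J-Bnd} and Lemma \ref{Linear-Lem},
$[g(y,\xi)]\leq C(R+\eps^{1/4}\|\xi\|_X)$.  Choose $C_2\geq1$ large and
then $c_2$ small.  By \eqref{three-Bnds}, $\Psi_y$ maps the ball
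$\|\xi\|_X\leq C_2R^2$ into itself, with Lipschitz constant at most
$C\eps^{1/4}R\leq\frac12$.  Its unique fixed point
$\xi(y)=(S(y),r(y))$ in this ball satisfies
\begin{equation}
  \label{xi-Lip}
  \|\xi(y_1)-\xi(y_2)\|_X \leq CR\,[\iota J(y_1-y_2)]
  \leq CR\,\|y_1-y_2\|_H \,.
\end{equation}
We define
$$
  \KK_\eps(y) = \YY S(y) \,.
$$
This map is continuous.  It is compact by the first inequality in
\eqref{xi-Lip} and the compactness of $J$.

To prove (R1), let $g^0=g_w+\iota y$.  By \eqref{coeffs},
\eqref{fluxes}, and \eqref{K-Def},
$$
  \KK(y) = \YY\big(\QQ(g^0,g^0)+\eps\,\Phi\cdot v-v\cdot\grad g_w\big) \,.
$$
Consequently
$$
  \KK_\eps(y)-\KK(y)
  = \YY\QQ(e,2g^0+e) - \eps^2\,\YY\big(\Phi\cdot(\gradv g_w-vg_w)\big) \,,
$$
where $e=\iota(Jy-y)+\DD\xi(y)$.  The last term does not depend on $y$
and is $O(\eps\Lambda)$.  In the norm $\|\cdot\|_4$, the map
$y\mapsto e$ is bounded by $C\eps^{1/4}R^2$ and has Lipschitz constant
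at most $C\eps^{1/4}R$.  Since
$\|\YY\QQ(f,g)\|_H\leq C\|f\|_4\|g\|_4$, we obtain (R1).

If $y=\KK_\eps(y)$, then $g^y=g(y,\xi(y))$ equals $g_w+h$, so that
$1+\eps g^y$ is a solution.  The bounds in (R2) follow from
\eqref{Linear-Est} and the bound on $e$.  The solution determines $\xi$,
and hence $y=\YY S$.  This proves (R2).

Finally, let $G=1+\eps g$ be as in (R3), and let
$\sigma=\|G-1\|_\infty$.  Its data $\xi$ belong to $X$.  Because
$g^\perp=h^\perp$ and $\|g\|_\infty=\sigma/\eps$, estimate
\eqref{Linear-Est} gives
$$
  \|g^\perp\|_4^2 \leq C\|h^\perp\|_2\|g\|_\infty \leq C\sigma\|\xi\|_X \,,
  \qquad
  \eps^{3/2}\|g\|_\infty^2 \leq C\sigma\big(\Lambda+\|\xi\|_X\big) \,.
$$
Inserting these into \eqref{xi-Eqn} and \eqref{three-Bnds} yields
$$
  \|\xi\|_X \leq C\big(\|Pg\|_4^2+\Lambda^2\big)
              + C\big(\sigma+\eps^{1/2}\Lambda\big)\|\xi\|_X \,.
$$
For small $c_2$ we conclude that $\|\xi\|_X\leq Cc_2R\leq R$, and by
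\eqref{Y-Bnd} that $y=\YY S$ lies in $B_R$.  Uniqueness for $\Psi_y$
gives $\xi=\xi(y)$.  Hence $y$ is a fixed point of $\KK_\eps$ and
$G=G^y$.
\end{proof}


\section{The Entropy Bound}

In \cite{EGKM} the sign of the steady solution is deduced from its
dynamical stability.  That route is closed for large data, so we argue
by comparison.

\begin{Lem}
\label{Positivity-Lem}
If $\eps$ and $\sigma=\|G-1\|_\infty$ are small enough, then the
solution $G$ is nonnegative.
\end{Lem}

\begin{proof}
Write $\QQ(G,G)=\QQ^+(G,G)-a_GG$, where $\QQ^+$ is the symmetric
bilinear gain term.  For small $\sigma$ we have $a_G\geq a/2$ and
$\<\gamma_+G\>_\pO>0$, so that $\gamma_-G\geq0$.  Let $G^\pm$ be the
positive and negative parts of $G$, and let $m=\|G^-\|_\infty$.  Then
$G^+\leq1+\sigma\varpi$ and $G^-\leq m\varpi$.  Moreover $G^-$ vanishes
unless $\sigma\varpi\geq1$, which forces $|v|$ to be large when $\sigma$
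is small.

The identity $\varpi'\varpi_1'=\varpi\varpi_1$ gives
$\QQ^+(\varpi,\varpi)\leq Ca\varpi$.  We also have Grad's bound
$\QQ^+(1,\varpi)\leq C\varpi$.  To see it, write
$\varpi'=\varpi\varpi_1/\varpi_1'$.  The velocity $v_1'$ is uniformly
distributed over a sphere of diameter $|v_1-v|$, so the integral of
$|(v_1-v)\cdot\omega|/\varpi_1'$ over $\omega$ is bounded.  Therefore
$$
  \QQ^+(G,G) \geq -2\QQ^+(G^+,G^-) \geq -Cm\,(1+\sigma a)\,\varpi \,.
$$

Let $Z=-G-\frac12m\varpi$.  Since $|\TT\varpi|\leq C\eps^2a\varpi$, on
the set where $Z>0$ we have
$$
  \eps\,\TT Z + a_GZ
  \leq m\varpi\big(C+C\sigma a+C\eps^3a-\tfrac14a\big) \leq 0 \,,
$$
because $a$ is large there.  Also $Z\leq0$ on $\Sigma_-$.  Integrating
the equation for $(MZ^+)^2$ gives $\iint a_G(MZ^+)^2\dv\dx\leq0$.  Thus
$Z\leq0$, so that $m\leq m/2$ and $m=0$.
\end{proof}

\begin{Prop}
\label{Entropy-Prop}
Fix $\Phi$, $u_w$, and $\theta_w$.  There exists $C_*<\infty$ such that,
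if $\eps$ and $\sigma=\|G-1\|_\infty$ are small enough, then the
solution $G=1+\eps g$ satisfies $\|Pg\|_4\leq C_*$.
\end{Prop}

\begin{proof}
In this proof constants may depend on the wall data.  We use an
extension $(U,\Theta)$ with a new thickness $\ell$, to be chosen, and we
write $C_\ell$ for constants that depend on $\ell$.  By Lemma
\ref{Positivity-Lem}, $G\geq0$.  The entropy dissipation rate and the
Darroz\`es-Guiraud information are the nonnegative functions of $x$
given by
\begin{gather*}
  \RR = \frac14\iiint\big(G_1'G'-G_1G\big)
        \log\frac{G_1'G'}{G_1G}\;|(v_1-v)\cdot\omega|
        \,{\mathrm d}\omega\,M_1\dv_1\,M\dv \,, \\
  \EE = \Big\<\One_{\Sigma_+}\,\gamma G\,
        \log\frac{\gamma G}{W\<\gamma_+G\>_\pO}\;v\cdot n\Big\> \,.
\end{gather*}
We set $f=G-1$ and
$$
  \delta^2 = \frac1{\eps^2}\int_\Omega\RR\dx + \frac1\eps\int_\pO\EE\ds \,.
$$
We will show that $\delta=O(\eps)$.

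\smallskip
\noindent
{\em The entropy balance.}
Let
$$
  \chi = \frac{|v|^2}2 - \frac{|v-\eps U|^2}{2(1+\eps\Theta)}
         - \frac52\log(1+\eps\Theta) \,.
$$
This is a collision invariant, and on $\pO$ the difference
$\chi-\log W$ does not depend on $v$.  Multiply \eqref{BE} by
$\log G-\chi$ and integrate.  Because the boundary mass flux vanishes,
the boundary term reduces to the integral of $\EE$.  We obtain
\begin{equation}
  \label{Balance}
  \eps\,\delta^2
  = -\int_\Omega\<G\,v\cdot\grad\chi\>\dx
    + \eps^2\int_\Omega\frac{\Phi\cdot\<(v-\eps U)G\>}{1+\eps\Theta}\dx \,.
\end{equation}
To justify this, apply the chain rule with $\log(MG+\tau)$ and let
$\tau\to0$.  The gain term converges monotonically.  The other terms
converge because $MG|\log(MG)|$ has a Gaussian bound.  Hence all terms
are integrable and the usual symmetrization applies.  In particular
$\delta<\infty$.

\smallskip
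\noindent
{\em The defects.}
The inequality $4(\sqrt s-\sqrt t)^2\leq(s-t)\log(s/t)$, the bound
$G\leq C\varpi$, and the Cauchy-Schwarz inequality give
\begin{equation}
  \label{Q-R}
  |\QQ(G,G)|_* + \big|a^{-1}\QQ(\sqrt G,\sqrt G)\big|_a \leq C\RR^{1/2} \,.
\end{equation}
As in \cite{GS09}, we use the fluctuation $j=\sqrt G-1$.  It satisfies
$|j|\leq|f|$, so that $|j|_a\leq C\sigma$ and
$|j^2|_*\leq C\sigma|j|_a$.  From
$\LL j=\QQ(j,j)-\QQ(\sqrt G,\sqrt G)$ and \eqref{Q-L2} we get
$$
  |j^\perp|_a \leq C\big(\sigma|j|_a+\RR^{1/2}\big) \,.
$$
Since $f=2j+j^2$, we also have $|Pj|_a\leq|Pf|_a+C\sigma|j|_a$.  For
small $\sigma$ it follows that $|j|_a\leq C(|Pf|_a+\RR^{1/2})$.  As
$|f^\perp|_*$ is bounded in any case, we conclude that
\begin{equation}
  \label{perp-R}
  |f^\perp|_* \leq C\big(\sigma|Pf|_a+\min(\RR,1)^{1/2}\big) \,.
\end{equation}

On the boundary we write
$$
  b = \gamma f-\<\gamma_+f\>_\pO
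    = \big(\gamma G-W\<\gamma_+G\>_\pO\big)+(W-1)\<\gamma_+G\>_\pO \,.
$$
The first term vanishes on $\Sigma_-$ and has zero flux through
$\Sigma_+$.  The inequality $(\sqrt s-\sqrt t)^2\leq s\log(s/t)-s+t$,
the Cauchy-Schwarz inequality, and \eqref{W-Bnd} therefore give
\begin{equation}
  \label{b-E}
  |b|_\partial \leq C\big(\min(\EE,1)^{1/2}+\eps\big) \,.
\end{equation}

Apply Proposition \ref{Defect-Prop} to $f$, with
$q=\eps^{-1}\QQ(G,G)+\eps^2\Phi\cdot v$.  By \eqref{Q-R} the resulting
$y$ satisfies $\|y\|_H\leq C\delta$.  By \eqref{perp-R} and \eqref{b-E},
for $p=2$ and $p=4$,
\begin{equation}
  \label{Defect-NL}
\begin{aligned}
  \|Pf-\iota y\|_p \leq C\Big(
   & \sigma\|Pf\|_p + \big\|\min(\RR,1)^{1/2}\big\|_{L^p(\Omega)} \\
   & + \big\|\min(\EE,1)^{1/2}\big\|_{L^{2p/3}(\pO)} + \eps\Big) \,.
\end{aligned}
\end{equation}
Take $p=2$ and absorb the first term.  This gives
$\|Pf\|_2\leq C(\delta+\eps)$.  With \eqref{perp-R} it shows that
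$e=f-\iota y$ satisfies
\begin{equation}
  \label{e-Bnd}
  \big\|\,|e|_*\big\|_{L^2(\Omega)}
  \leq C\big(\sigma+\eps^{1/2}\big)\delta + C\eps \,.
\end{equation}
None of the constants so far depends on $\ell$.

\smallskip
\noindent
{\em Closing the balance.}
We have $\<v\chi\>=\eps U/(1+\eps\Theta)$, which is tangent to $\pO$.
Hence $\int_\Omega\<v\cdot\grad\chi\>\dx=0$, and $G$ may be replaced by
$f$ in the first integral of \eqref{Balance}.  Furthermore
$$
  \big|v\cdot\grad\chi-\eps\,\LL Z\big| \leq C_\ell\,\eps^2(1+|v|)^3 \,,
  \qquad Z = \Ah:\grad U+\Bh\cdot\grad\Theta \,.
$$
Dividing \eqref{Balance} by $\eps$, we find
$$
  \delta^2 \leq \Big|\int_\Omega\<Z\,\LL f\>\dx\Big|
                + C_\ell\,\eps\,(\delta+\eps) \,.
$$
We decompose
$$
  \LL f = \QQ(\iota y,\iota y) + \QQ(e,2\iota y+e) - \QQ(G,G) \,.
$$
By \eqref{fluxes} and \eqref{Hopf}, the first term contributes at most
$C\Lambda\ell\,\delta^2$.  The second is estimated by \eqref{Q-Linf} and
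\eqref{e-Bnd}.  By \eqref{Q-R} the third contributes at most
$C_\ell\,\eps\delta$.  Altogether,
$$
  \delta^2 \leq C\Lambda\ell\,\delta^2
  + C_\ell\Big(\big(\sigma+\eps^{1/2}\big)\delta^2+\eps\delta+\eps^2\Big) \,.
$$
Fix $\ell$ so that $C\Lambda\ell\leq\frac12$, and then take $\sigma$ and
$\eps$ small.  We conclude that $\delta\leq C\eps$.

It follows that $\int_\Omega\RR\dx\leq C\eps^4$ and
$\int_\pO\EE\ds\leq C\eps^3$.  Therefore
$$
  \big\|\min(\RR,1)^{1/2}\big\|_{L^4(\Omega)} \leq C\eps \,, \qquad
  \big\|\min(\EE,1)^{1/2}\big\|_{L^{8/3}(\pO)} \leq C\eps^{9/8} \,.
$$
Since $\|\iota y\|_4\leq C\delta\leq C\eps$, estimate \eqref{Defect-NL}
with $p=4$ gives $\|Pf\|_4\leq C\eps$.  This is the assertion, because
$f=\eps g$.
\end{proof}

\noindent
{\bf Remark.}  Proposition \ref{Entropy-Prop} does not follow from the
linear theory alone.  That theory bounds $g$ by a constant plus
$\|Pg\|_4^2$, which is useful only for small data.  In the entropy
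balance the quadratic term appears only against the gradient of the
background flow, where \eqref{Hopf} makes it small.


\end{document}
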